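\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}

\title[Quantized blowup rates without symmetry]{Quantization of type II blowup rates for the semilinear heat equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Blowup rate, blowup profile, type II blowup, semilinear heat equation, complex time}

\begin{document}

\begin{abstract}
We consider the equation $\partial_tu=\Delta u+u^p$ above the Joseph--Lundgren exponent. Herrero and Vel\'azquez found solutions which blow up by concentrating a steady state at the scales
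$$\lambda(t)\sim c\,(T-t)^{k/\alpha},\qquad k\in\mathbb N,\quad k>\alpha/2,$$
where $\alpha=\alpha(N,p)$ is explicit. That no other scale occurs was known for radial solutions, by intersection comparison. We prove it with no symmetry, for single-point blowup and all but finitely many $p$, and we give the profiles of the solution and of its gradient. The main point is that such a blowup can never be faster than all powers of $T-t$. The proof is a Newton scheme on shrinking discs of the complex time plane.
\end{abstract}

\maketitle

\section{Introduction}

We study nonnegative solutions of
\begin{equation}\label{eq}
\partial_tu=\Delta u+u^p\quad\text{in }\Omega\times(0,T),\qquad u(0)=u_0\in L^\infty(\Omega),
\end{equation}
in either of the following settings:
\begin{itemize}
\item[(D)] $\Omega\subset\R^N$ is a smooth bounded domain, $u=0$ on $\partial\Omega$, and $p>1$ is real.
\item[(C)] $\Omega=\R^N$, $u_0$ has compact support, and $p\ge2$ is an integer.
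\end{itemize}
If the maximal existence time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$; see \cite{QS}. We say that $u$ blows up \emph{only at the origin} if $0\in\Omega$ and $u$ is bounded on $(\Omega\setminus B_r)\times(0,T)$ for each $r>0$. The blowup is of type I if $(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}$ is bounded, and of type II otherwise.

For the stable type I regime, the profile of $u$ was constructed by Bricmont and Kupiainen \cite{BK} and by Merle and Zaag \cite{MZ}, and the profile of $\nabla u$ by Duong, Ghoul and Zaag \cite{DGZ}. In that regime the rate is dictated by the ODE $u'=u^p$. In the type II regime, finding the rate is the main problem.

\medskip

Let $N\ge11$ and $p>p_{JL}=1+\frac4{N-4-2\sqrt{N-1}}$. Put
$$m=\frac2{p-1},\qquad b=pm(N-2-m),\qquad U(x)=\big(m(N-2-m)\big)^{\frac1{p-1}}|x|^{-m}.$$
The function $U$ is the singular steady state. One has $pU^{p-1}=b|x|^{-2}$ and $b<(N-2)^2/4$. We define
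$$\delta=\frac{N-2}2-m,\qquad \nu=\sqrt{\frac{(N-2)^2}4-b},\qquad \alpha=\delta-\nu\in(2,\delta).$$
By \cite{GNW,Li}, there is a smooth, radial, strictly decreasing steady state $Q$ such that
$$0<Q<U,\qquad Q(x)=U(x)\big(1-|x|^{-\alpha}+o(|x|^{-\alpha})\big)\quad\text{as }|x|\to\infty.$$
We write $Q_\lambda=\lambda^{-m}Q(\cdot/\lambda)$.

Herrero and Vel\'azquez \cite{HV} constructed, for each integer $k>\alpha/2$, radial solutions which concentrate $Q_{\lambda(t)}$ with $\lambda(t)$ of order $(T-t)^{k/\alpha}$; see also \cite{Mi04}. Building on the work of Matano and Merle \cite{MM04,MM09}, Matano \cite{Ma} and Mizoguchi \cite{Mi07,Mi11} proved that, under suitable assumptions on $p$ and $u_0$, \emph{radial} type II solutions have no other rate. Their arguments count intersections of graphs, and have no counterpart for nonradial solutions.

Without symmetry, the literature on this regime consists of constructions. Collot \cite{Co} obtained the same rates in arbitrary smooth bounded domains, and asked whether the nonradial instabilities could produce new type II mechanisms around $Q$. Other type II singularities are built on lower dimensional steady states \cite{CMR,DMWZ}. Quittner and Souplet \cite{QS26} recently showed that blowup at space infinity can be arbitrarily fast. For nonradial rigidity results at the energy-critical exponent, see Kim and Merle \cite{KM}.

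\medskip

Our result shows that concentration of $Q$ at a single point produces no new rate.

\begin{theorem}[Quantized rates and profiles]\label{main}
Let $N\ge11$, $p>p_{JL}$ and $\alpha/2\notin\mathbb N$. In setting {\rm(D)} or {\rm(C)}, let $u\ge0$ blow up at time $T$ only at the origin. Assume that:
\begin{itemize}
\item[(H1)] For one sequence $t_n\to T$, $(T-t_n)^{m/2}u(\sqrt{T-t_n}\,\cdot\,,t_n)\to U$ in $L^2_{loc}(\R^N)$.
\item[(H2)] There are $\beta,r_0>0$ such that, for $T-r_0^2<t<T$ and $\varphi\in C_c^\infty(B_{r_0})$,
$$p\int u^{p-1}(t)\varphi^2\le(1-\beta)\int|\nabla\varphi|^2.$$
\end{itemize}
Then there are an integer $k>\alpha/2$ and $c_*>0$ such that the following holds, with
$$\lambda(t)=c_*(T-t)^{k/\alpha}$$
and with $a(t)$ any maximum point of $u(\cdot,t)$.
\begin{itemize}
\item[$(i)$] (Rate): As $t\to T$,
$$\|u(t)\|_{L^\infty}\sim Q(0)\,\lambda(t)^{-m},\qquad \|\nabla u(t)\|_{L^\infty}\sim\|\nabla Q\|_{L^\infty}\,\lambda(t)^{-m-1}.$$
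\item[$(ii)$] (Intermediate profile): We have $a(t)=o(\sqrt{T-t})$ and, as $(x,t)\to(0,T)$,
$$\frac{u(x,t)}{Q_{\lambda}(x-a)}\to1,\qquad (\lambda+|x-a|)^{m+1}\,|\nabla u(x,t)-\nabla Q_{\lambda}(x-a)|\to0.$$
\item[$(iii)$] (Final profile): As $x\to0$, $u(x,T)\sim U(x)$ and $\nabla u(x,T)\sim\nabla U(x)$.
\end{itemize}
\end{theorem}

\begin{remark}[The hypotheses]
Suppose that $u(x,t)\sim Q_{\mu(t)}(x-z(t))$ as $(x,t)\to(0,T)$, for arbitrary functions with $\mu+|z|=o(\sqrt{T-t})$. Then (H1) holds, and (H2) follows from $Q<U$ and Hardy's inequality. By $(ii)$, the converse is true as well. So the theorem covers every single-point blowup by concentration of $Q$, and for these it answers the question of \cite{Co} in the negative. No smallness of the data and no a priori bound on the rate are assumed. For each $N$, the condition $\alpha/2\notin\mathbb N$ removes finitely many exponents.
\end{remark}

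\begin{remark}[The main difficulty]
The coefficient $f(t)$ in $u\approx U(1-f(t)|x|^{-\alpha})$ determines the scale, through $\lambda^\alpha\approx f$. An expansion in eigenfunctions cannot prevent $f$ from vanishing to infinite order at $T$. Unique continuation does not apply directly either, because the nonradial part of $u-U$ need not vanish to infinite order.

We show instead that $f$ is holomorphic in $t$ up to errors that are much smaller than $f$. The reason is that a core of size $\lambda$ has a tail of size $\lambda^\alpha$, while its energy norm is only $\lambda^\delta$, and $\delta>\alpha$. The order of vanishing of a holomorphic function is finite and is an integer, which gives both the polynomial bound and the quantization.

Some ingredients are classical. Energy estimates along complex rays go back to Foias and Temam \cite{FT}, and changes of variables depending on a parameter are a standard route to analyticity \cite{An}. The iteration follows the pattern of KAM theory. Its last step uses the central index of a power series, a discrete form of Hadamard's three circles theorem.
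\end{remark}

\begin{remark}[What is not proved]
We do not know whether (H1) implies (H2). We do not treat $p\le p_{JL}$, the resonant exponents, or other blowup limits. The single-point assumption and the conditions in (D) and (C) are what allow us to approximate $u$ away from the origin by functions holomorphic in time.
\end{remark}

Throughout the paper, $C$ and $c$ denote large and small positive constants which may depend on $u$. When $C$ appears in an exponent, it depends only on $N$ and $p$.

\section{Mathematical setting}

We write $r=|y|$ and $P_R(x,t)=B_R(x)\times(t-R^2,t)$. We fix a smooth radial cut-off $\chi$, with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. Decreasing $r_0$ and $\beta$, we may assume that $B_{2r_0}\subset\Omega$ and $b\le(1-\beta)(N-2)^2/4$. We call $P_{r_0}(0,T)$ the \emph{stable region}.

\medskip

- \textit{The linearized operator.} By Hardy's inequality,
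\begin{equation}\label{hardy}
\int|\nabla\varphi|^2-\frac b{r^2}|\varphi|^2\ge\beta\int|\nabla\varphi|^2 .
\end{equation}
The $H^1$ solutions of $(\Delta+b/r^2)z=0$ in a ball are series in the functions $Ur^{\nu_l-\delta}Y_l$, where $Y_l$ is a spherical harmonic of degree $l$ and $\nu_l=\sqrt{\nu^2+l(l+N-2)}$. Since $\delta^2-\nu^2=4\delta+2m$,
\begin{equation}\label{roots}
\nu_0-\delta=-\alpha,\qquad \nu_1-\delta=-1,\qquad \nu_2=\sqrt{\delta^2+2m+4}>\delta.
\end{equation}
The functions with $l=1$ are the derivatives of $U$.

\medskip

- \textit{Consequences of the hypotheses.} Let $V$ be a translate of $U$ or of some $Q_\lambda$. Let $z$ be either $(u-V)_+$ or $(V-u)_+$. By convexity, $z$ is a subsolution with potential $pu^{p-1}$ in the first case, and $pV^{p-1}$ in the second. Hence (H2) and \eqref{hardy} give, in the stable region and whenever $z\varphi\in H^1_0(B_{r_0})$,
\begin{equation}\label{energy}
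\frac12\frac d{dt}\int z^2\varphi^2+\beta\int|\nabla(z\varphi)|^2\le\int z^2|\nabla\varphi|^2 .
\end{equation}
The next three lemmas are proved in the appendix.

\begin{lemma}\label{Lreg}
Let $P_R=P_R(x,t)$ lie in the stable region.
\begin{itemize}
\item[$(i)$] We have $\int_{B_{R/2}(x)}u^2(t)\le CR^{N-2m}$.
\item[$(ii)$] Let $V$ and $z$ be as above, with $V\le M_0R^{-m}$ on $B_R(x)$. If $E:=R^m\big(|P_R|^{-1}\iint_{P_R}z^2\big)^{1/2}$ is at most $c(M_0)$, then $z\le C(M_0)ER^{-m}$ on $P_{R/2}$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{Lconv}
As $\theta\to0$, $\theta^{m/2}u(\sqrt\theta\,y,T+\theta s)\to U(y)$ in $C^\infty_{loc}\big((\R^N\setminus\{0\})\times(-\infty,0]\big)$.
\end{lemma}

Put $\alpha'=(\alpha+\delta)/2$.

\begin{lemma}\label{Lcore}
There is $c_0>0$ with the following property. Let $\Lambda$ be large, let $A\ge e^{-\Lambda}$, and let $B_{4\ell}(x_0)\times[t-2\Lambda^2\ell^2,t]$ lie in the stable region. Suppose that
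$$|u(x_0+y,t')/U(y)-1|\le A\qquad\text{for }\tfrac54\ell\le r\le\tfrac74\ell,\quad t-\Lambda^2\ell^2\le t'\le t.$$
Then $|u(x_0+y,t)/U(y)-1|\le CA(\ell/r)^{\alpha'}$ whenever $r\le\ell$ and $A(\ell/r)^{\alpha'}\le c_0$.
\end{lemma}

\medskip

- \textit{The solution away from the origin.} Put $u_T=u(\cdot,T)$ and
$$h=U\min\big(1,\operatorname{dist}(\cdot,\partial\Omega)/r_0\big),$$
so that $h=U$ in case (C). In case (C), $u$ and its derivatives have Gaussian decay at infinity, uniformly for $t$ near $T$. In case (D), Hopf's lemma gives $u\ge c\operatorname{dist}(\cdot,\partial\Omega)$ for $t$ near $T$. Differentiating \eqref{eq} repeatedly in $t$ and using boundary $L^q$ estimates then gives $|\partial_t^iu|\le C_i\operatorname{dist}(\cdot,\partial\Omega)$ near $\partial\Omega$.

Together with Lemma \ref{Lconv}, this shows that $u_T/U\to1$ at the origin, that $u_T\le Ch$, and that $u_T\ge ch$ in case (D). It also shows that, for each $i\ge1$ and each fixed $\rho_0>0$,
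\begin{equation}\label{far}
|\partial_t^iu(y,t)|\le\varpi(r)r^{-2i}h(y)\qquad\text{for }T-t\le\min(r^2/\rho_0^2,\,T/2),
\end{equation}
where $\varpi$ is bounded and $\varpi(r)\to0$ as $r\to0$.

\medskip

- \textit{Moving coordinates.} Given a vector field $\Xi(y,t)$ with small gradient, put
$$X=y+\Xi,\qquad J=\det DX,\qquad G=(DX^{\top}DX)^{-1},$$
$$\Delta_X=J^{-1}\operatorname{div}(JG\nabla\,\cdot\,),\qquad \cA=\Delta_X+(DX^{-1}\partial_tX)\cdot\nabla.$$
If $\Xi$ is real, then $\tilde u(y,t)=u(X(y,t),t)$ solves $\partial_t\tilde u=\cA\tilde u+\tilde u^p$. We use the same formulas when $\Xi$ and $t$ are complex. Finally,
$$D(\theta)=\{t\in\mathbb C:|t-T|<\theta\},\qquad I(\theta)=(T-\theta,T).$$

\section{The major steps of the proof, assuming a technical result}

We first fix some exponents, all depending only on $N$ and $p$. Let $\bar p=\min(p,2)$, and choose $\iota\in(0,1/5]$ such that
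\begin{equation}\label{iota}
(1-\iota)\min(2,\delta/\alpha')\ge1+3\iota,\qquad \bar p\ge1+3\iota .
\end{equation}
Set
$$\omega=\min(1,\nu_2-\delta),\qquad \eta=\omega/4,\qquad M=3N,\qquad K=4(\alpha+2)/\eta.$$
The last exponent $\kappa>0$ is small compared with all of these. In particular $C\kappa<\eta\iota/10$ for each exponent $C$ that occurs below.

To a time scale $\theta$ and a length $\ell\ll\sqrt\theta$ we attach
$$\rho=\frac\ell{\sqrt\theta},\qquad \Lambda=|\ln\rho|,\qquad \eps=\rho^\eta,\qquad A=\eps^{1-\iota},\qquad \gamma=\rho^{\kappa^2},$$
$$W=\Big(1+\frac{r^2}\theta\Big)^{1/2},\qquad \Pi=\Big(\frac\ell r\Big)^{\delta}W^{-M}U .$$
The letter $L$ stands for any quantity of the form $\gamma^{-C}$.

\begin{definition}[Holomorphic approximations]\label{def}
A \emph{$(\theta,\ell,\sigma)$-approximation} is a triple $(\Xi,v,f)$, holomorphic in $t\in D(\theta)$ and real for real $t$, with the following properties. The field $\Xi$ is smooth in $y$, and $v\in W^{2,q}_{loc}(\overline\Omega\setminus\{0\})$ for all $q<\infty$.
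\begin{itemize}
\item[(A1)] $\Xi=\xi(t)$ for $r\le2\ell$, $\Xi=0$ for $r\ge r_0$, and
$$\sum_{i=1}^2r^{i-1}\big(|\nabla^i\Xi|+\theta|\partial_t\nabla^i\Xi|\big)+\sqrt\theta\,|\partial_t\Xi|\le\sigma.$$
\item[(A2)] $v=U(1-f(t)r^{-\alpha})$ for $r\le2\ell$, and $|f|+\theta|\partial_tf|\le A\ell^\alpha$.
\item[(A3)] $|v-u_T|+\theta|\partial_tv|\le\sigma h$ for $r\ge\ell$, and $|U-u_T|\le\sigma h$ for $r\le\ell$.
\item[(A4)] The residual $R=\partial_tv-\cA v-v^p$ satisfies $|R|\le\eps\Pi r^{-2}$ for $r\ge\ell$.
\item[(A5)] $|u(X(y,t),t)-v(y,t)|\le\eps\Pi$ for $r\ge\ell$ and $t\in I(\theta)$.
\end{itemize}
\end{definition}

In case (D), condition (A3) with $\sigma$ small keeps $v/u_T$ close to $1$. So $v^p$ is defined by the principal branch, and $v=0$ on $\partial\Omega$.

\begin{proposition}[The first approximation]\label{Pinit}
Given $\rho_0\in(0,1)$ and $\sigma>0$, for all small $\theta$ there is a $(\theta,\rho_0\sqrt\theta,\sigma)$-approximation with $\Xi=0$ and $f=0$.
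\end{proposition}

\begin{proof}
Fix an integer $n\ge(M+\delta)/2+1$, and let $\ell=\rho_0\sqrt\theta$. Let $S$ be the Taylor polynomial of order $n$ of $u$ in $t$ at $t=T$. Put $v=U+(1-\chi(y/2\ell))(S-U)$.

We have $\sup_{r\ge\ell}\varpi(r)\theta/r^2\to0$ as $\theta\to0$, and $\Pi\ge c(\rho_0)(\theta/r^2)^{n-1}U$ for $r\ge\ell$. So (A3) and (A5) follow from \eqref{far}, Taylor's formula and Lemma \ref{Lconv}.

The residual of $S$ vanishes to order $n$ at $t=T$. By \eqref{far}, it is $O(Ur^{-2})$ for $|t-T|\le cr^2$. By Schwarz's lemma it is therefore $O((\theta/r^2)^nUr^{-2})$ on $D(\theta)$, once $r/\sqrt\theta$ is large. (In case (C) and for $r\ge1$, use instead that this residual is a polynomial in $t$ with rapidly decaying coefficients.) This gives (A4) for $r\ge R_0\sqrt\theta$, with $R_0=R_0(\rho_0)$ large. For $\ell\le r\le R_0\sqrt\theta$, (A4) follows from Lemma \ref{Lconv}.
\end{proof}

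The next statement is the core of the paper. It is proved in Section \ref{Sstep}.

\begin{proposition}[Improvement of the approximation]\label{Pstep}
There are $\sigma_*,\rho_*,\theta_*>0$ such that the following holds. Let $(\Xi,v,f)$ be a $(\theta,\ell,\sigma)$-approximation with $\sigma\le\sigma_*$, $\rho\le\rho_*$ and $\theta\le\theta_*$. Then there is a holomorphic function $g$ on $D((1-2\gamma)\theta)$, real for real $t$, with
$$|g|\le L\eps\ell^\alpha,$$
which has the following property. Put $f_+=f+g$ and $\ell_+=\rho^\kappa\ell$. Let $\theta_+$ be any number in $[\rho^{K\kappa}\theta,(1-4\gamma)\theta]$ such that
\begin{equation}\label{cond}
|f_+|+\theta_+|\partial_tf_+|\le A_+\ell_+^\alpha\quad\text{on }D(\theta_+),
\end{equation}
where $A_+$ is attached to $(\theta_+,\ell_+)$. Then $f_+$ is the last component of a $(\theta_+,\ell_+,\sigma+\eps^{1/2})$-approximation.
\end{proposition}

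The disc $D(\theta_+)$ may be almost as large as $D(\theta)$. This is what rules out very fast blowup in the following iteration.

\begin{proposition}[Finite order of vanishing]\label{Piter}
Let $\sigma\in(0,\sigma_*)$. There are an integer $k>\alpha/2$, a real number $f_\infty\ne0$ and a sequence of $(\theta_j,\ell_j,\sigma)$-approximations $(\Xi_j,v_j,f_j)$, with $\rho_j\to0$ and $\theta_{j+1}/\theta_j\to0$, such that, uniformly for $\theta_{j+2}/2\le T-t\le2\theta_{j+1}$,
\begin{equation}\label{concl}
f_j(t)\sim f_\infty(T-t)^k,\qquad \eps_j\ell_j^\alpha\ll(T-t)^k\ll\ell_j^\alpha,\qquad T-t\ge\rho_j\theta_j .
\end{equation}
\end{proposition}

\begin{proof}
For $f=\sum_if^{(i)}(T-t)^i$, put $\|f\|_\theta=\sup_i|f^{(i)}|\theta^i$. Let
$$\eta_1=\eta(1-\iota/2),\qquad \tau(\theta,\ell)=(\ell/\sqrt\theta)^{\eta_1}\ell^\alpha,\qquad \tau_j=\tau(\theta_j,\ell_j).$$
We start from Proposition \ref{Pinit}, applied with $\sigma/2$. We take $\rho_0$ small, and then $\theta_0$ small depending on $\rho_0$.

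\medskip

\textbf{Step 1: Choice of the discs.} Suppose that the $j$th approximation is constructed, with $\|f_j\|_{\theta_j}\le\tau_j$. Proposition \ref{Pstep} provides $f_{j+1}$ and $\ell_{j+1}=\rho_j^\kappa\ell_j$. Put $\hat\theta_j=(1-3\gamma_j)\theta_j$ and $e_j=\rho_j^{\eta\iota/4}$, and note that $e_j\ll\gamma_j$. By Cauchy's estimates,
\begin{equation}\label{incr}
\|f_{j+1}-f_j\|_{\hat\theta_j}\le e_j\tau_j,\qquad\text{hence}\qquad \|f_{j+1}\|_{\hat\theta_j}\le2\tau_j .
\end{equation}
Let $\theta_{j+1}$ be the largest $\theta\le(1-4\gamma_j)\theta_j$ such that $\|f_{j+1}\|_\theta\le\tau(\theta,\ell_{j+1})$. By the choice of $K$, the value $\theta=\rho_j^{K\kappa}\theta_j$ satisfies this inequality. So $q_j:=\theta_{j+1}/\theta_j\ge\rho_j^{K\kappa}$. By definition,
\begin{equation}\label{rec}
\tau_{j+1}=\rho_j^{\kappa(\alpha+\eta_1)}q_j^{-\eta_1/2}\,\tau_j\ge\rho_j^{\kappa(\alpha+1)}\tau_j,\qquad
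\rho_{j+1}=\rho_j^{1+\kappa}q_j^{-1/2}\le\rho_j^{9/10}.
\end{equation}
Summing the power series, we find on $D(\theta_{j+1})$ that
$$|f_{j+1}|+\theta_{j+1}|\partial_tf_{j+1}|\le C\gamma_j^{-2}\tau_j\le\rho_{j+1}^{-\eta\iota/2}\tau_{j+1}=A_{j+1}\ell_{j+1}^\alpha .$$
Thus \eqref{cond} holds. The construction continues as long as $\rho_j\le\rho_*$ and $\sum_{i\le j}\eps_i^{1/2}\le\sigma/2$.

We shall see that $\Lambda_j$ increases geometrically, except at two steps at most, and possibly during a final run in which it decreases geometrically. In that run we stop as soon as $\rho_j\ge\rho_0$. By \eqref{rec}, we always have $\rho_j\le\rho_0^{4/5}$. So both conditions hold if $\rho_0$ is small.

\medskip

\textbf{Step 2: Some index is saturated.} Call $j$ \emph{saturated} if $\|f_j\|_{\theta_j}=\tau_j$. If $j+1$ is not saturated, then $q_j=1-4\gamma_j$ and $\rho_{j+1}\le\rho_j^{1+\kappa/2}$.

Suppose that no index is saturated. Then $\sum\gamma_j<\infty$, so $\theta_j\to\theta_\infty>0$, while $\ell_j\to0$. By (A2) and (A5), $\|u(t)\|_{L^\infty}\ge c\ell_j^{-m}$ for all $j$ and all $t\in I(\theta_\infty)$. This is impossible, since $u$ is bounded at times before $T$.

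\medskip

\textbf{Step 3: The central index does not increase.} For saturated $j$, let $k_j$ be the largest $i$ such that $|f_j^{(i)}|\theta_j^i=\tau_j$. By \eqref{incr} and \eqref{rec},
$$k_j\ln(\hat\theta_{j-1}/\theta_j)\le\kappa(\alpha+2)\Lambda_{j-1}.$$
If $q_{j-1}<\rho_{j-1}^\kappa$, this gives $k_j\le2(\alpha+2)$. Otherwise $\gamma_j\le\gamma_{j-1}^{1+\kappa/2}$, and the logarithm is at least $\gamma_{j-1}$. In both cases $k_j\gamma_j\le1$. Therefore $(\hat\theta_j/\theta_j)^i\ge e^{-4}$ for $i\le k_j$, and \eqref{incr} yields
\begin{equation}\label{coef}
\begin{gathered}
|f_{j+1}^{(i)}-f_j^{(i)}|\,\theta_j^i\le Ce_j\tau_j\quad(i\le k_j),\\
|f_{j+1}^{(i)}|\,\hat\theta_j^i\le(1+Ce_j)\,|f_{j+1}^{(k_j)}|\,\hat\theta_j^{k_j}\quad(i>k_j).
\end{gathered}
\end{equation}

At $\theta=(1-4\gamma_j)\theta_j$, the first line gives $\|f_{j+1}\|_\theta\ge c\tau_j>\tau(\theta,\ell_{j+1})$. Hence $j+1$ is saturated. Since $\theta_{j+1}\le(1-\gamma_j)\hat\theta_j$ and $e_j\ll\gamma_j$, the second line gives $k_{j+1}\le k_j$. The first line also gives $\frac12q_j^{k_j}\le\tau_{j+1}/\tau_j\le2q_j^{k_{j+1}}$.

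Write $q_j=\rho_j^{\kappa x_j}$, so that $\rho_{j+1}=\rho_j^{1+\kappa(1-x_j/2)}$. Then \eqref{rec} shows that
\begin{equation}\label{xj}
\frac{\alpha+\eta_1-C/(\kappa\Lambda_j)}{k_j+\eta_1/2}\le x_j\le\frac{\alpha+\eta_1+C/(\kappa\Lambda_j)}{k_{j+1}+\eta_1/2}.
\end{equation}
As $\alpha/2$ is not an integer, there is $c_1>0$ such that
$$\Lambda_{j+1}\ge(1+c_1)\Lambda_j\ \text{ if }k_{j+1}>\alpha/2,\qquad \Lambda_{j+1}\le(1-c_1)\Lambda_j\ \text{ if }k_j<\alpha/2.$$
This is the behavior announced in Step 1. The two exceptional steps are the first saturation and the passage of $k_j$ below $\alpha/2$.

\medskip

\textbf{Step 4: The central index stays above $\alpha/2$.} Otherwise we reach a saturated index $j$ with $k_j<\alpha/2$ and $\rho_j\ge\rho_0$. Let $t\in I(\theta_j)$. By Lemma \ref{Lconv}, $u(x,t)=(1+o(1))U(x)$ for small $|x|\ge\ell_j$, where $o(1)\to0$ as $\theta_0\to0$ with $\rho_0$ fixed. Moreover $u$ is bounded away from the origin.

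Applying (A2) and (A5) at the point $y$ of length $\ell_j$ in the direction of $\xi_j(t)$, we deduce that $|\xi_j(t)|\le\ell_j$. We can then choose $y$ with $|y|=|y+\xi_j(t)|=\ell_j$, and we obtain
$$|f_j(t)|\,\ell_j^{-\alpha}\le\eps_j+o(1).$$

On the other hand, the Taylor coefficients of $F(z)=f_j(T-\theta_jz)/\tau_j$ have modulus at most $1$, and one of index less than $\alpha/2$ has modulus $1$. Such functions form a compact family in the unit disc which does not contain $0$. So $\sup_{0<z<1/2}|F|\ge c(\alpha)$. Thus $c(\alpha)\eps_j^{1-\iota/2}\le\eps_j+o(1)$, which is false for our choice of $\rho_0$ and $\theta_0$.

\medskip

\textbf{Step 5: Conclusion.} The construction therefore never stops, and $k_j$ equals a constant $k>\alpha/2$ for large $j$. We have $\rho_j\to0$, and $q_j\to0$ by \eqref{xj}. By \eqref{coef} and $\sum e_j<\infty$, the coefficient $f_j^{(k)}$ tends to a limit $f_\infty\neq0$. Hence $\tau_j\sim|f_\infty|\theta_j^k$.

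Let $\theta=T-t\in[\theta_{j+2}/2,2\theta_{j+1}]$. The terms of $f_j(t)$ of index $i>k$ add up to $O(\tau_j(\theta/\theta_j)^{k+1})=o(\theta^k)$. For $i<k$, \eqref{incr} and \eqref{rec} give
$$|f_j^{(i)}|\theta_{j+3}^i\le\tau_{j+3}+\sum_{l=j}^{j+2}e_l\tau_l\le2\tau_{j+3}.$$
So these terms are $O(\theta^k\theta_{j+3}/\theta)=o(\theta^k)$. Finally,
$$\rho_j^{C\kappa}\tau_j\le c\tau_{j+2}\le\theta^k\le C\tau_j,\qquad \theta\ge\rho_j^{C\kappa}\theta_j,\qquad \tau_j=\eps_j^{1-\iota/2}\ell_j^\alpha.$$
This proves \eqref{concl}.
\end{proof}

\section{The proof of Theorem \ref{main}}

Item $(iii)$ is contained in Lemma \ref{Lconv}. For the other items, fix a small $\sigma$ and apply Proposition \ref{Piter}. Given $t$ near $T$, choose $j$ with $\theta_{j+2}<T-t\le\theta_{j+1}$, and drop the index $j$. Put
$$x_0=\xi(t),\qquad \bar\ell=\tfrac32\ell,\qquad t_1=t-\Lambda^2\ell^2,\qquad r=|x-x_0|.$$
By \eqref{concl}, $t-t_1=o(T-t)$. By (A1), $\xi$ moves by at most $\Lambda^2\rho\ell\ll\eps\ell$ during $[t_1,t]$. So (A2), (A5) and \eqref{concl} give
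\begin{equation}\label{bdry}
u(x,t')=U(x-x_0)\big(1-(1+o(1))f_\infty(T-t)^kr^{-\alpha}\big)\qquad\text{for }r=\bar\ell,\ t'\in[t_1,t].
\end{equation}

\medskip

\textbf{Step 1: $f_\infty>0$.} By convexity, $z=u-U(\cdot-x_0)$ satisfies $\partial_tz\ge(\Delta+b/r^2)z$. Suppose that $f_\infty<0$. Then $z\ge\eps U(\bar\ell)$ for $r=\bar\ell$, by \eqref{bdry} and \eqref{concl}. Consider
$$\underline z=U(\bar\ell)\Big(\frac{\bar\ell}r\Big)^{m+\alpha}\Big[\eps-2\Big(2-\frac{r^2}{\bar\ell^2}\Big)e^{-(t'-t_1)/\bar\ell^2}\Big].$$
Since $N-2(m+\alpha)=2+2\nu$, this is an $H^1$ subsolution of the same equation in $\{r<\bar\ell\}$. It lies below $z$ for $r=\bar\ell$, and also for $t'=t_1$, because $z\ge-U$. By \eqref{hardy} the comparison principle applies, so $z\ge\underline z$.

At time $t$ we have $\underline z>0$, because $e^{-4\Lambda^2/9}\ll\eps$. Hence $u(t)$ is unbounded near $x_0$, a contradiction.

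\medskip

\textbf{Step 2: The core.} Put $c_*=f_\infty^{1/\alpha}$ and $\lambda=\lambda(t)$. By \eqref{concl}, $\eps^{1/\alpha}\ell\ll\lambda\ll\ell$. Fix a small $s>0$. By \eqref{bdry} and the expansion of $Q$, the two functions
$$\big(u-Q_{(1-s)\lambda}(\cdot-x_0)\big)_+\qquad\text{and}\qquad\big(Q_{(1+s)\lambda}(\cdot-x_0)-u\big)_+$$
vanish for $r=\bar\ell$ and $t'\in[t_1,t]$.

We apply \eqref{energy} in $\{r<\bar\ell\}$ with $\varphi=1$. By Poincar\'e's inequality and Lemma \ref{Lreg}$(i)$, their squared $L^2$ norms are at most $Ce^{-c\Lambda^2}\ell^{N-2m}$ for $t'\in[t-\ell^2,t]$. Lemma \ref{Lreg}$(ii)$, on cylinders of radius $\lambda$, then shows that both functions are $o(\ell^{-m})$ for $r\le\ell$ at time $t$. Since $s$ is arbitrary,
\begin{equation}\label{core}
u(x,t)\sim Q_{\lambda}(x-\xi(t))\qquad\text{uniformly for }|x-\xi(t)|\le\ell .
\end{equation}

\medskip

\textbf{Step 3: Conclusion.} For $|y|\ge\ell$, conditions (A1), (A3) and (A5) give
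$$u(X(y,t),t)=u_T(y)+O(\sigma+\eps)U(y),\qquad X(y,t)-\xi(t)=y+O(\sigma|y|).$$
Together with \eqref{core}, this proves that $\|u(t)\|_{L^\infty}\sim Q(0)\lambda^{-m}$ and that $a(t)=\xi(t)+o(\lambda)$. In particular, $k$ and $c_*$ do not depend on $\sigma$. It also proves that
$$\limsup_{(x,t)\to(0,T)}\Big|\frac{u(x,t)}{Q_\lambda(x-a)}-1\Big|\le C\sigma .$$
Letting $\sigma\to0$ gives the first limit in $(ii)$. Since $\lambda=o(\sqrt{T-t})$, Lemma \ref{Lconv} gives $a(t)=o(\sqrt{T-t})$.

For the gradient, let $d=\lambda+|x-a|$, and argue along a sequence $(x,t)\to(0,T)$. If $d\ge c\sqrt{T-t}$, the claim follows from Lemma \ref{Lconv}. If $d=o(\sqrt{T-t})$, then for $t'\in[t-d^2,t]$ we have $\lambda(t')\sim\lambda(t)$ and, by (A1), $a(t')=a(t)+o(d)$. So $u-Q_{\lambda(t)}(\cdot-a(t))=o(d^{-m})$ on $P_{d/2}(x,t)$, where both functions are $O(d^{-m})$. Interior parabolic estimates give the second limit in $(ii)$, and the gradient rate in $(i)$ follows. This proves Theorem \ref{main}, assuming Proposition \ref{Pstep}. \qed

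\section{Improvement of the approximation}\label{Sstep}

We prove Proposition \ref{Pstep} in three parts. We first control the true solution inside the core, for real times. We then solve the linearized equation on a complex disc, and finally we build the new approximation.

Define
$$\cV=pv^{p-1}\ \text{ for }r\ge\ell,\qquad \cV=b/r^2\ \text{ for }r<\ell,\qquad \mathcal L=\partial_t-\cA-\cV .$$
From (A3) and the properties of $u_T$, we have on $D(\theta)$, for $\theta_*$ small,
\begin{equation}\label{pot}
|\cV|\le\frac{b+C\sigma_*}{r^2}+\frac1\theta,\qquad |\partial_t\cV|\le\frac{C\sigma_*}{\theta r^2}.
\end{equation}

\medskip

\textbf{Part 1: The true solution inside the core}

Let $\tilde u=u\circ X$ and $e=\tilde u-v$, for real $t$. On a time interval of length $\Lambda^2\ell^2\ll\gamma\theta$, the center $\xi$ moves by less than $A\ell$. So (A2), (A5) and Lemma \ref{Lcore} give, for $t\in I((1-\gamma/2)\theta)$,
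\begin{equation}\label{inner}
|\tilde u/U-1|\le CA(\ell/r)^{\alpha'}\le\tfrac12\qquad\text{for }\ell_1\le r\le\ell,
\end{equation}
where $\ell_1$ is defined by $A(\ell/\ell_1)^{\alpha'}=c$, with $c$ small. Note that $\ell_1\ll\ell_+$.

Put $\hat e=(1-\chi(y/2\ell_1))\,e$ and $t_0=T-(1-\gamma)\theta$. We claim that on $[t_0,T)$,
\begin{equation}\label{ehat}
\mathcal L\hat e=-R\,\mathbf 1_{r\ge\ell}+F,\qquad |F|\le C\eps^{1+3\iota}\,\Pi r^{-2}.
\end{equation}
There are four contributions to $F$, and we estimate them using \eqref{iota}.
\begin{itemize}
\item For $r\ge\ell$, the term $\tilde u^p-v^p-pv^{p-1}e$ is at most $CU^{p-1}|e|\,(|e|/U)^{\bar p-1}\le C\eps^{\bar p}\Pi r^{-2}$.
\item For $\ell_1\le r<\ell$, by \eqref{inner}, the term $\tilde u^p-U^p-pU^{p-1}(\tilde u-U)$ is at most
$$C\big(A(\ell/r)^{\alpha'}\big)^{\min(2,\delta/\alpha')}Ur^{-2}\le CA^{\min(2,\delta/\alpha')}\Pi r^{-2}.$$
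\item For $r<\ell$ we have $(\Delta+b/r^2)(v-U)=0$. What remains of the equation for $v$ is $\partial_tv-\partial_t\xi\cdot\nabla v=O(\rho)\Pi r^{-2}$.
\item For $2\ell_1\le r\le4\ell_1$, interior estimates give $|e|+r|\nabla e|\le CU$. So the cut-off terms are $O(Ur^{-2})=O(A^{\delta/\alpha'})\Pi r^{-2}$.
\end{itemize}
This proves \eqref{ehat}.

\medskip

\textbf{Part 2: The linearized equation on a disc}

We solve
\begin{equation}\label{zeta}
\mathcal L\zeta=-R\,\mathbf 1_{r\ge\ell},\qquad \zeta|_{\partial\Omega}=0,\qquad \zeta(t_0)=\hat e(t_0),
\end{equation}
for $t\in D((1-\gamma)\theta)$. The initial time $t_0$ is the leftmost point of this disc.

\medskip

\textbf{Step 1: The energy estimate on the whole disc.} Put $Z=J^{1/2}W^{M-2}\zeta$ and $\mathbf j=\frac12\nabla\ln J$, so that $|\mathbf j|\le C\sigma_*/r$. Equation \eqref{zeta} becomes
$$\langle\partial_tZ,\varphi\rangle+\mathfrak a_t(Z,\varphi)+\mathfrak r_t(Z,\varphi)=\langle R_1,\varphi\rangle,\qquad R_1=-J^{1/2}W^{M-2}R\,\mathbf 1_{r\ge\ell},$$
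where
$$\mathfrak a_t(Z,\varphi)=\int G(\nabla Z-Z\mathbf j)\cdot(\nabla\bar\varphi-\bar\varphi\,\mathbf j)-\cV Z\bar\varphi.$$
The form $\mathfrak r_t$ collects the drift, the time derivative of $J$ and the derivatives of $W$. With $\|\cdot\|$ the $L^2$ norm, (A1) and Hardy's inequality give
$$|\mathfrak r_t(Z,Z)|\le C\theta^{-1/2}\|Z\|\|\nabla Z\|+C\theta^{-1}\|Z\|^2 .$$
The coefficients of $\mathfrak a_t$ are real for real $t$. Hence \eqref{hardy}, (A1) and \eqref{pot} give, for $\sigma_*$ small,
\begin{equation}\label{forms}
\operatorname{Re}\mathfrak a_t(Z,Z)\ge\frac\beta2\|\nabla Z\|^2-\frac{\|Z\|^2}\theta,\qquad
|\operatorname{Im}\mathfrak a_t(Z,Z)|\le C\sigma_*\frac{|\operatorname{Im}t|}\theta\|\nabla Z\|^2 .
\end{equation}

Every point of the disc lies on a chord $t=t_0+se^{i\psi}$ with $|\psi|<\pi/2$ and $0\le s\le2\theta\cos\psi$. Along it, $|\operatorname{Im}t|\le2\theta\cos\psi$. So the imaginary part of $\mathfrak a_t$ is absorbed even when the chord is almost vertical:
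$$\operatorname{Re}\big(e^{i\psi}\mathfrak a_t(Z,Z)\big)\ge\cos\psi\,\Big(\frac\beta4\|\nabla Z\|^2-\frac{\|Z\|^2}\theta\Big).$$
Using $|\langle R_1,Z\rangle|\le C\|rR_1\|\|\nabla Z\|$ and Young's inequality, we get
$$\frac d{ds}\|Z\|^2\le\frac C{\cos\psi}\Big(\frac{\|Z\|^2}\theta+\|rR_1\|^2\Big).$$
The factor $1/\cos\psi$ is compensated by the length of the chord. Gronwall's lemma yields
$$\|Z(t)\|^2\le C\big(\|Z(t_0)\|^2+\theta\sup\|rR_1\|^2\big)\qquad\text{on }D((1-\gamma)\theta).$$
Recall that $\Pi$ is a constant multiple of $\ell^\delta r^{-(N-2)/2}W^{-M}$. So (A4) gives $\|rR_1\|^2\le C\Lambda\eps^2\ell^{2\delta}$. Also, (A5) and \eqref{inner} give $\|Z(t_0)\|^2\le C(\eps^2+A^2\rho^2)\ell^{2\delta}\theta$. Therefore $\|Z\|\le L\eps\ell^\delta\sqrt\theta$. On $D((1-\frac54\gamma)\theta)$, Cauchy's estimate for $\partial_tZ$ and the first inequality in \eqref{forms} give
\begin{equation}\label{H1}
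\theta^{-1/2}\|Z\|+\|\nabla Z\|\le L\eps\ell^\delta .
\end{equation}

These estimates apply to Galerkin approximations in a real basis of $H^1_0(\Omega)$, which solve linear ODEs with holomorphic coefficients. By Montel's theorem, we obtain a solution $\zeta$ which is holomorphic with values in $H^1_0$ and satisfies \eqref{H1}. For real $t$, it is the usual real energy solution of \eqref{zeta}.

\medskip

\textbf{Step 2: Pointwise bounds.} Put $\varrho=\min(r,\sqrt\theta)/4$. By \eqref{H1} and Hardy's inequality,
$$\|\zeta\|_{L^2(B_\varrho(y)\cap\Omega)}\le L\eps\ell^\delta\varrho\,W^{2-M}.$$
At each time, $\zeta$ solves the elliptic equation $(\cA+\cV)\zeta=\partial_t\zeta+R\mathbf 1_{r\ge\ell}$. We alternate $W^{2,q}$ estimates on $B_\varrho(y)\cap\Omega$ with Cauchy's estimate for $\partial_t\zeta$, on slightly smaller balls and discs. A bounded number of steps is needed, and each costs a factor $C/\gamma$. On $D((1-\frac32\gamma)\theta)$, this gives
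$$|\zeta|+\varrho|\nabla\zeta|\le L\eps\,\Pi\,W^{(N+2)/2}.$$
Near $\partial\Omega$ we have $\zeta|_{\partial\Omega}=0$ and $\varrho^{-1}\le CW$. Thus, on $D((1-2\gamma)\theta)$,
\begin{equation}\label{point}
|\zeta|+\theta|\partial_t\zeta|\le L\eps\,(\Pi/U)\,W^Nh\qquad\text{in }\Omega\setminus\{0\}.
\end{equation}

For $r<\ell$, the equation reads
$$(\Delta+b/r^2)\zeta=F_0:=\partial_t\zeta-\partial_t\xi\cdot\nabla\zeta.$$
Its coefficients are smooth there, so the same argument gives $r^i|\nabla^i\zeta|\le L\eps\Pi$ for $i\le2$ and $r\le\ell/2$. Moreover,
\begin{equation}\label{F0}
|F_0|\le L\eps\rho\,(r/\ell)\,\Pi r^{-2}\quad\text{for }r<\ell,
\end{equation}
and $r|\nabla F_0|$ obeys the same bound for $r\le\ell/2$.

\medskip

\textbf{Step 3: Expansion in the core.} In $B_{\ell/2}$, write $\zeta=\zeta_1+\zeta_2$, where $\zeta_2\in H^1_0(B_{\ell/2})$ solves $(\Delta+b/r^2)\zeta_2=F_0$. By \eqref{hardy} and \eqref{F0}, $\|\nabla\zeta_2\|\le L\eps\rho\ell^\delta$. Hence $r^i|\nabla^i\zeta_2|\le L\eps\rho\Pi$ for $i\le2$ and $r\le\ell/4$.

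We expand $\zeta_1$ in spherical harmonics and use \eqref{roots}. This gives
\begin{equation}\label{exp}
\zeta=-g(t)\,Ur^{-\alpha}+d(t)\cdot\nabla U+\zeta^\flat,\qquad |g|\le L\eps\ell^\alpha,\quad |d|\le L\eps\ell,
\end{equation}
with
$$r^i|\nabla^i\zeta^\flat|\le L\eps\big((r/\ell)^\omega U+\rho\Pi\big)\qquad\text{for }i\le2,\ r\le\ell/4 .$$
The functions $g$ and $d$ are fixed multiples of spherical moments of $\zeta$ on $\{r=\ell/2\}$. So they are holomorphic in $t$, and real for real $t$. This defines $g$. Since $\ell_+=\rho^\kappa\ell$, we also have
\begin{equation}\label{flat}
r^i|\nabla^i\zeta^\flat|\le L\eps\rho^{\kappa\omega}U\qquad\text{for }i\le2,\ \ell_+\le r\le4\ell_+ .
\end{equation}

\medskip

\textbf{Step 4: Comparison with the true solution.} We have $-\Delta\Pi=\frac{(N-2)^2}{4r^2}\Pi+O(\Pi/\theta)$. By (A1) and \eqref{pot}, for a suitable constant $C_1$ and for $\sigma_*$ small,
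$$\mathcal L\big(e^{C_1(t-t_0)/\theta}\Pi\big)\ge\frac{\nu^2}{2}\,\Pi r^{-2}\qquad\text{for }t\in[t_0,T),\ y\ne0 .$$
By \eqref{ehat} and \eqref{zeta}, $\mathcal L(\hat e-\zeta)=F$, with zero initial and boundary values.

Subtract a multiple of the barrier from $\pm(\hat e-\zeta)$. The positive part of the difference belongs to $L^2_tH^1_0$, by Hardy's inequality and $|\nabla\Pi|\le C\Pi/r$. It is a subsolution, so it vanishes by the energy estimate. We conclude that
\begin{equation}\label{close}
|\tilde u-v-\zeta|\le C\eps^{1+3\iota}\Pi\qquad\text{for }r\ge4\ell_1,\ t\in[t_0,T).
\end{equation}

\medskip

\textbf{Part 3: The new approximation}

Let $\chi_1=\chi(8y/\ell)$ and $\chi_2=\chi(y/2\ell_+)$. On $D(\theta_+)$, define
$$\Xi_+=\Xi-\chi_1d,\qquad f_+=f+g,\qquad v_+=v+\zeta-\chi_1\,d\cdot\nabla U-\chi_2\,\zeta^\flat .$$
Condition (A1), with $\sigma+\eps^{1/2}$, follows from \eqref{exp} and Cauchy's estimate. Condition (A2) follows from \eqref{exp} and \eqref{cond}.

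Put $A_*=\rho^{-C\kappa}A$. For $\ell_+\le r\le\ell$ we have
$$|v_+-U|+\theta|\partial_tv_+|\le A_*U\le\eps^{1/2}U.$$
Together with \eqref{point}, this gives (A3).

It remains to check (A4) and (A5). The bounds on $\ell_+$ and $\theta_+$ imply that $\eps_+\ge\eps\rho^{\kappa\eta}$ and $\Pi_+\ge\rho^{C\kappa}\Pi$. Also $\Pi_+\ge cU$ for $r\le4\ell_+$, and $\omega=4\eta$. Therefore
\begin{equation}\label{budget}
\eps^{1+2\iota}\Pi+L\eps\rho^{\kappa\omega}U\,\mathbf 1_{r\le4\ell_+}\ll\eps_+\Pi_+\qquad\text{for }r\ge\ell_+ .
\end{equation}
So it suffices to bound $r^2|R_+|$ and $|u\circ X_+-v_+|$ by a multiple of the left-hand side of \eqref{budget}.

\medskip

- \textit{The region $r\ge\ell$.} Here $X_+=X$ and $v_+=v+\zeta$. So (A5) follows from \eqref{close}. By \eqref{zeta},
$$R_+=-\big[(v+\zeta)^p-v^p-pv^{p-1}\zeta\big].$$
By \eqref{point} and $M=3N$, we get $|R_+|\le Ch^p|\zeta/h|^2\le L\eps^2\Pi r^{-2}$.

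\medskip

- \textit{The region $\ell_+\le r<\ell$.} Here $X_+=y-\chi_1d+\xi$. Extend $U$ holomorphically as a power of $y\cdot y$, and put $\hat U=U(y-\chi_1d)$. The identity
$$\Delta_{X_+}\hat U+\hat U^p=0$$
holds for real $d$ by a change of variables, and hence for complex $d$. Write $v_+=\hat U+\phi$. Then
$$\phi=(v-U)+\zeta-\chi_2\zeta^\flat+\phi_1,\qquad \phi_1=U-\chi_1d\cdot\nabla U-\hat U.$$
We have $r^i|\nabla^i\phi_1|\le A_*^2U$ for $i\le2$, and $|\phi|\le A_*U$. On the support of $\chi_1$, we also have $r^i|\nabla^i\phi|\le A_*U$ for $i\le2$, and $\nabla(\chi_1d)$ and $r\nabla^2(\chi_1d)$ are $O(A_*)$. Outside that support, $\Delta_{X_+}=\Delta$. The time derivative and the drift contribute $O(\rho^{1-C\kappa})Ur^{-2}$. Altogether,
$$R_+=-(\Delta+b/r^2)\big((v-U)+\zeta-\chi_2\zeta^\flat\big)+O(A_*^2+\rho^{1-C\kappa})\,Ur^{-2}.$$
The function $v-U$ lies in the kernel of $\Delta+b/r^2$. The contribution of $\zeta$ is bounded by \eqref{F0}, and that of $\chi_2\zeta^\flat$ by \eqref{flat}. Since $A_*^2+\rho^{1-C\kappa}\le\eps^{1+2\iota}$ and $U\le C\Pi$ in this region, (A4) follows.

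For real $t$, we have $u(X_+(y,t),t)=\tilde u(y-\chi_1d,t)$. By \eqref{close} and Taylor's formula,
$$\tilde u(y-\chi_1d,t)=(v+\zeta)(y,t)-\chi_1d\cdot\nabla U+O(A_*^2U+\eps^{1+3\iota}\Pi).$$
The main term equals $v_++\chi_2\zeta^\flat$. So (A5) follows from \eqref{flat} and \eqref{budget}. This completes the proof of Proposition \ref{Pstep}, and of Theorem \ref{main}. \qed

\appendix
\section{Some technical estimates}

The arguments in this appendix are of standard type. For uniqueness of blowup limits in the related setting of mean curvature flow, see \cite{FH}.

\begin{proof}[Proof of Lemma \ref{Lreg}]
By scaling, we take $R=1$.

$(i)$ Let $\varphi$ be a high power of a cut-off function, and put $Y=\int u^2\varphi^2$. Multiply \eqref{eq} by $u\varphi^2$, and apply (H2) to $u\varphi$. Then
$$\tfrac12Y'+(p-1)\int u^{p+1}\varphi^2\le\int u^2|\nabla\varphi|^2\le\frac{p-1}2\int u^{p+1}\varphi^2+C .$$
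Hence $Y'+cY^{(p+1)/2}\le C$. This bounds $Y$ after unit time, whatever its initial value.

$(ii)$ The function $(V-u)_+$ is a subsolution with bounded potential, so the estimate is classical for it. For the other function, let $0\le s\le1$ and $z_s=(u-V-s)_+$. Where $z_s>0$, we have $u^p-V^p\le pu^{p-1}z_s+Cs$. Test the equation with $z_s\varphi^2$, where $\varphi$ is a parabolic cut-off, and use (H2):
$$\sup_t\int z_s^2\varphi^2+\iint|\nabla(z_s\varphi)|^2\le C\iint z_s^2\big(|\nabla\varphi|^2+|\varphi\,\partial_t\varphi|\big)+Cs\iint z_s\varphi^2 .$$
Take the levels $s_i=s_\infty(1-2^{-i})$, with $s_\infty\le1$. Let $Y_i=\iint z_{s_i}^2$, over cylinders shrinking from $P_1$ to $P_{1/2}$. Since $s_\infty z_{s_{i+1}}\le2^{i+1}z_{s_i}^2$, the parabolic Sobolev inequality gives
$$Y_{i+1}\le C^{i+1}s_\infty^{-4/(N+2)}Y_i^{1+2/(N+2)}.$$
So $Y_i\to0$ for $s_\infty=CE$, as in De Giorgi's argument.
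\end{proof}

\begin{proof}[Proof of Lemma \ref{Lconv}]
Let $w(y,s)$ be the function $(T-t)^{m/2}\chi(4x/r_0)u(x,t)$ in the variables $y=x/\sqrt{T-t}$ and $s=-\ln(T-t)$. Let $\mu=e^{-|y|^2/4}$. The cut-off acts where $u$ is smooth up to time $T$. So the Giga--Kohn energy \cite{GK},
$$\mathcal E=\int\Big(\frac12|\nabla w|^2+\frac m4w^2-\frac{w^{p+1}}{p+1}\Big)\mu,$$
satisfies $\mathcal E'\le-\frac12\int|\partial_sw|^2\mu+O(\exp(-ce^s))$. We shall use the inequality
\begin{equation}\label{gauss}
\int|\nabla(z\mu^{1/2})|^2\le\int|\nabla z|^2\mu+\frac N4\int z^2\mu.
\end{equation}

By Lemma \ref{Lreg}$(i)$, $w$ is bounded in $L^2_\mu$. By (H2) and \eqref{gauss},
$$p\int w^{p+1}\mu\le\int|\nabla w|^2\mu+C.$$
Hence $w$ is bounded in $H^1_\mu\cap L^{p+1}_\mu$, and $\iint|\partial_sw|^2\mu<\infty$. The $\omega$-limit set of $w$ in $L^2_\mu$ is therefore compact and connected, and it contains $U$ by (H1). Its elements are weak solutions in $H^1_\mu\cap L^{p+1}_\mu$ of
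$$\Delta w-\tfrac12y\cdot\nabla w-\tfrac m2w+w^p=0.$$
By Fatou's lemma, they satisfy the inequality in (H2) on all of $\R^N$.

We claim that $U$ is isolated in this set. Suppose that $w_n\to U$, with $w_n\neq U$, and put $z_n=(w_n-U)/\|w_n-U\|_{L^2_\mu}$. Test the equation for $z_n$ with $z_n$, and treat the positive and negative parts as in \eqref{energy}. With \eqref{gauss}, this shows that $z_n$ is bounded in $H^1_\mu$. So a subsequence converges in $L^2_\mu$ to some $z\ne0$.

The estimate of Lemma \ref{Lreg}$(ii)$ passes to the $\omega$-limit set. Hence $z_n$ is locally bounded away from the origin, and $z\in H^1_\mu$ lies in the kernel of
$$\Delta-\tfrac12y\cdot\nabla-\tfrac m2+b/r^2.$$
The eigenfunctions of this operator are the functions $Ur^{\nu_l-\delta}Y_l$ times Laguerre polynomials in $r^2/4$. Its eigenvalues are $(\delta-\nu_l)/2-i$, with $i,l\ge0$. By \eqref{roots} and $\alpha/2\notin\mathbb N$, none of them is zero. This proves the claim, and so $w(s)\to U$.

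Consequently, the rescaled solutions in the statement converge to $U$ in $L^2_{loc}(\R^N)$ at each negative time. By Lemma \ref{Lreg}$(i)$ and dominated convergence, they converge in $L^2_{loc}(\R^N\times(-\infty,0])$. Lemma \ref{Lreg}$(ii)$ and parabolic regularity finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lcore}]
We take $x_0=0$. Put $z=u-U$ and
$$E(R)=R^m\Big(|P_R|^{-1}\iint_{P_R(0,t)}z^2\Big)^{1/2}.$$
Apply \eqref{energy} with $\varphi=1$ on $B_{5\ell/4}$ and $\varphi=0$ outside $B_{7\ell/4}$. Then $Y=\int z^2\varphi^2$ satisfies
$$Y'+c\ell^{-2}Y\le CA^2\ell^{N-2m-2}.$$
At time $t-\Lambda^2\ell^2$ we have $Y\le C\ell^{N-2m}$, by Lemma \ref{Lreg}$(i)$. So $E(5\ell/4)\le C(A+e^{-c\Lambda^2})\le CA$.

We claim that there are $s_0\in(0,1/4)$ and $E_0>0$ such that
\begin{equation}\label{iter}
E(R)\le E_0\quad\Longrightarrow\quad E(s_0R)\le s_0^{-\alpha'}E(R).
\end{equation}
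If this fails for a given $s_0$ and every $E_0$, we obtain by scaling solutions $u_n$ in $P_1$ which satisfy the inequality in (H2), have $E_n(1)\to0$, and violate \eqref{iter}. Put $z_n=(u_n-U)/E_n(1)$.

By \eqref{energy}, $z_n$ is bounded in $L^\infty_tL^2\cap L^2_tH^1$ on $P_{3/4}$. By Lemma \ref{Lreg}$(ii)$, a subsequence converges locally uniformly away from $y=0$. By Hardy's inequality, it also converges in $L^2(P_{1/2})$. The limit $z_\infty$ is an energy solution of $\partial_tz_\infty=(\Delta+b/r^2)z_\infty$.

The function $r^{m+\alpha}z_\infty$ solves the heat equation with weight $r^{-2(m+\alpha)}$. Solutions of that equation are locally bounded in terms of their weighted $L^2$ norm \cite{MT}. So $|z_\infty|\le Cr^{-m-\alpha}$ in $P_{1/2}$, and $\lim E_n(s_0)/E_n(1)\le Cs_0^{-\alpha}$. For $s_0$ small, this is a contradiction.

Iterating \eqref{iter} gives $E(R)\le CA(\ell/R)^{\alpha'}$ for $R\le5\ell/4$, as long as the right-hand side is small. Lemma \ref{Lreg}$(ii)$, applied on $P_{r/4}(y,t)$, gives the pointwise bound.
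\end{proof}

\end{document}
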